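\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbf C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\KK}{{\mathbf K}}
\newcommand{\FF}{{\mathbf F}}
\newcommand{\EE}{{\mathbf E}}
\newcommand{\Aff}{{\mathbf A}}
\newcommand{\oh}{{\mathcal O}}
\newcommand{\Nov}{{\mathsf Q}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}
\title[Quantum cohomology of Calabi-Yau hyperplane sections]
{Quantum cohomology of Calabi-Yau hyperplane sections:\\
existence of the mirror differential equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose a Calabi-Yau manifold is an ample divisor on a normal projective
variety which is not a cone. We prove that its quantum differential equations
have rational coefficients after a mirror transformation. No condition is
imposed on the singularities of the ambient variety. For $3$-folds with $b_2=1$
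we deduce that the instanton numbers come from a fourth order Fuchsian operator
over $\QQ$, with rational exponents and $N$-integral mirror map.
\end{abstract}
\maketitle

\setcounter{section}{-1}

\section{Introduction}

By a Calabi-Yau manifold we mean a smooth connected complex projective variety
with trivial canonical bundle. Let $X$ be a Calabi-Yau $3$-fold with $b_2=1$,
and let $H$ be the ample generator of $H^2(X,\ZZ)/torsion$. With
$D_Q=Q\frac{d}{dQ}$, the instanton numbers $n_d$ of $X$ are recorded by the
operator
\begin{equation}
\label{qd}
D_Q^2\frac{1}{K}D_Q^2,\qquad
K(Q)=\sum_{d\geq0}\langle H,H,H\rangle_d\,Q^d
=H^3+\sum_{d\geq1}n_dd^3\frac{Q^d}{1-Q^d}.
\end{equation}
Mirror symmetry predicts that (\ref{qd}) is a Picard-Fuchs operator written in
special coordinates. In suitable coordinates it should therefore have rational
coefficients and regular singularities, and the change of coordinates should be
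essentially integral. Tj\o tta \cite{T} confirmed this for R\o dland's Pfaffian
$3$-fold \cite{R}. That $3$-fold is a linear section of a singular variety, and
the proof replaces it by a zero locus in a homogeneous space, where the operator
can be computed. We show that the existence of such an operator follows from
being a hyperplane section alone.

An {\em extension} of $X$ is a normal projective variety $M$ containing $X$ as
an ample Cartier divisor. It is a {\em cone} if the graded ring
$\bigoplus_kH^0(M,\oh_M(kX))$ has the form $R[t]$, where $t$ is the section
defining $X$. We call $X$ {\em extendable} if it has an extension which is not a
cone. A cone is birational to $X\times\PP^1$, so any rationally connected
extension will do.

\begin{thm}
\label{one}
Let $X$ be an extendable Calabi-Yau $3$-fold with $b_2=1$. There are
$f_0,f_2\in\QQ(w)$, vanishing at $w=0$, such that the operator
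\begin{equation}
\label{pf}
D^4+Df_2D+f_0,\qquad D=w\frac{d}{dw},
\end{equation}
has the following properties.
\begin{enumerate}
\item[i)] It is equivalent to (\ref{qd}) under mirror transformations. That is,
if $I_0=1+O(w)$ and $I_1=\ln(w)I_0+O(w)$ are its holomorphic and logarithmic
solutions, then division by $I_0$ and the change of coordinates
$Q=\exp(I_1/I_0)$ carry its solutions to those of (\ref{qd}).
\item[ii)] All its singular points on $\PP^1$ are regular, with rational
exponents.
\item[iii)] The series $I_0$ and $Q$ lie in $\ZZ[1/N][[w]]$ for some $N\geq1$.
\end{enumerate}
\end{thm}

Thus (\ref{pf}) is self-dual, has maximal unipotent monodromy at $0$, and
satisfies the conditions defining a {\em Calabi-Yau operator} \cite{AZ,vS} in
their $N$-integral form, except possibly irreducibility. In particular $K$
converges, and the solutions continue analytically along every path in the
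$w$-line avoiding a finite set. The rationality statement holds in all
dimensions and with several parameters; this is Theorem~\ref{two}.

If $M$ is a Fano {\em manifold}, its small quantum product is polynomial in the
Novikov variables. The quantum hyperplane principle \cite{G1,Kim,Lee,CG} then
gives polynomial differential equations for $X$ by a Laplace transform
\cite{BCKS,Go,CCGGK}, and the regularity of such transforms is treated in
\cite{PS,Ch}. Integrality of mirror maps has been proved for hypergeometric and
toric families, see for instance \cite{LY,GHHPS}. When $M$ is singular one must
work on a resolution $Z$, where $-K_Z$ need not be nef. The quantum product may
then be an infinite series, and its Laplace transform an operator of infinite
order. Our proof gets around this by three observations:
\begin{enumerate}
\item[i)] Unless $M$ is a cone, $K_Z+X$ is effective (Section~2). A dimension
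count then shows that the quantum period of $Z$ has no terms in curve classes on
which $K_Z+X$ is negative.
\item[ii)] Since $c_1(X)=0$, this one vanishing statement controls the whole
fundamental solution of $Z$ along $X$. It makes the Laplace transform converge
on formal power series.
\item[iii)] The Laplace transform factors through the cokernel of an operator
which is {\em linear} in the new variable. This cokernel is defined over a field
of rational functions, and its rank is at most that of the cohomology restricted
to $X$.
\end{enumerate}
The cokernel in iii) is a variant of the local Fourier transform \cite{BE}.
Parts ii) and iii) of Theorem~\ref{one} are deduced in Section~2 from
rationality and the integrality of the $n_d$ \cite{IP}. The latter has also been
used to construct Frobenius structures \cite{BLP}.

Two parts of the mirror prediction are not proved here. We say nothing about
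Calabi-Yau manifolds which are not extendable, and we do not construct a family
of varieties whose periods solve (\ref{pf}).

\section{Gromov-Witten theory}

All invariants have genus $0$. We refer to \cite{CK,P} for the background.

\smallskip

\noindent{\bf Fundamental solutions.} For a smooth projective variety $Z$ put
$A^k(Z)=H^{2k}(Z,\QQ)$, and let $\{\Delta_i\}$, $\{\Delta^i\}$ be dual bases of
$A^\ast(Z)$. Curve classes $\beta$ are taken up to numerical equivalence. Let
$\Lambda$ be the Novikov ring of formal sums of monomials $\Nov^\beta$, with
$\beta$ effective, and let $\hbar$ have degree $1$. For
$\tau\in A^\ast(Z)\otimes\Lambda$ without constant term and
$\phi\in A^\ast(Z)$, set
\[
S^Z_\tau(\phi)=\phi+\sum_{(\beta,m)\neq(0,0)}\ \sum_i\frac{\Nov^\beta}{m!}
\Bigl\langle\frac{\Delta_i}{\hbar-\psi},\phi,
\underbrace{\tau,\ldots,\tau}_{m}\Bigr\rangle_\beta\Delta^i .
\]
Write $S^Z_0(\phi)=\sum_\beta\Nov^\beta S_\beta(\phi)$. If $\phi$ is
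homogeneous, then $S_\beta(\phi)$ is homogeneous of degree
$\deg\phi-c_1(Z)\cdot\beta$. By the string equation, the $A^0$-component of
$S_\beta(1)$ for $\beta\neq0$ is
\begin{equation}
\label{period}
\Bigl\langle\frac{pt}{\hbar(\hbar-\psi)}\Bigr\rangle_\beta .
\end{equation}
For $\alpha\in A^1(Z)$ the small quantum product satisfies the {\em quantum
differential equation}
\begin{equation}
\label{qde}
\sum_\beta\Nov^\beta\bigl(\alpha+\hbar\,(\alpha\cdot\beta)\bigr)S_\beta(\phi)
=S^Z_0(\alpha\ast\phi).
\end{equation}

\smallskip

\noindent{\bf Quantum hyperplane principle.} From now on $X$ is a Calabi-Yau
manifold of dimension $n\geq2$ and $M$ is an extension of $X$. Since $X$ is a
smooth Cartier divisor, $M$ is smooth along $X$. Fix a projective resolution
$\pi\colon Z\to M$ which is an isomorphism over the smooth locus, and let
$i\colon X\to Z$ be the inclusion. Put
\[
p=[X],\qquad\kappa=K_Z+X\qquad\text{in }A^1(Z).
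\]
The class $p$ is nef, and $i^\ast\kappa=0$. A connected curve of $p$-degree $0$
is contracted by $\pi$, hence misses $X$. Therefore
\begin{equation}
\label{zero}
i^\ast S_\beta(\phi)=0\qquad\text{if }\beta\neq0\text{ and }p\cdot\beta=0.
\end{equation}
We regard the invariants of $X$ as taking values in the Novikov ring of $Z$, by
means of $i_\ast$. Define
\[
I(\phi)=\sum_\beta\Nov^\beta\prod_{m=1}^{p\cdot\beta}(p+m\hbar)\;
i^\ast S_\beta(\phi).
\]
We use the quantum hyperplane principle in the following form.

\smallskip

\noindent{\em There is a $\tau\in A^\ast(X)\otimes\Lambda$ without constant term
such that for every $\phi\in A^\ast(Z)$}
\begin{equation}
\label{qhp}
I(\phi)=S^X_\tau(c(\phi)),\qquad
c(\phi)=\sum_\beta\Nov^\beta c_\beta(\phi),\quad
c_\beta(\phi)\in A^\ast(X)[\hbar].
\end{equation}

\smallskip

\noindent Indeed, by \cite[Theorem~2]{CG} and \cite[Theorem~1.1]{Co}, the
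hypergeometric modification of the big $J$-function of $Z$ by the nef line
bundle $\oh_Z(X)$ restricts to a family of points on Givental's cone of $X$ (up
to the usual sign of $\hbar$). Its value at the origin is $\hbar I(1)$, and its
derivative there in the direction $\phi$ is $I(\phi)$. By \cite{G2} the tangent
space at this point is the image of the polynomials in $\hbar$ under some
$S^X_\tau$, and it contains $I(1)$. This gives (\ref{qhp}).

The $\Nov^\beta$-coefficient of $S^X_\tau(c(1))$ is
$c_\beta(1)+\tau_\beta/\hbar$ plus terms involving only smaller classes. So
$\tau$ and $c(1)$, and then all $c(\phi)$, are uniquely determined by
(\ref{qhp}). Give $\Nov^\beta$ the degree $-\kappa\cdot\beta$. Then $I(\phi)$ is
homogeneous of degree $\deg\phi$, and the classes of curves in $X$ have degree
$0$. By uniqueness, $\tau$ is homogeneous of degree $1$ and $c(\phi)$ is
homogeneous of degree $\deg\phi$. In the same way (\ref{zero}) shows that $\tau$
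and $c(1)-1$ involve only classes with $p\cdot\beta>0$.

\smallskip

\noindent{\bf Two vanishing lemmas.} For the rest of this section we assume:
\begin{equation}
\label{eff}
K_Z+X\text{ is linearly equivalent to an effective divisor.}
\end{equation}
The first lemma is a dimension count on Givental's graph space. For an
enumerative treatment of the numbers (\ref{period}) on Fano manifolds, see
\cite{Ma}.

\begin{lem}
\label{point}
If $\kappa\cdot\beta<0$, then (\ref{period}) is zero.
\end{lem}

\begin{proof}
Let $\rho\colon Z\to\PP^s$ be the composite of $\pi$ with an embedding of $M$ by
$|mX|$. Choose a very general point $z_0\in Z$. Then
$\rho^{-1}(\rho(z_0))=\{z_0\}$, and every rational curve through $z_0$ is free
\cite[II.3.11]{Ko}. Put $\ell=p\cdot\beta$, so that $c_1(Z)\cdot\beta>\ell$.

Let $G$ be the stack of $1$-pointed stable maps to $Z\times\PP^1$ of class
$(\beta,1)$ which send the marked point to $(z_0,\infty)$. It has virtual
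dimension $c_1(Z)\cdot\beta$, and $\CC^\ast$ acts on it through $\PP^1$. A point
of $G$ consists of the graph of a map $f\colon\PP^1\to Z$ together with vertical
trees, of $p$-degrees $\ell_k$, attached over points $t_k\in\PP^1$. There is an
equivariant morphism $\mu$ from $G$ to the projective space of $(s+1)$-tuples of
binary forms of degree $m\ell$ \cite{G1}, \cite[Chapter~11]{CK}. It assigns to
such a point the tuple defining $\rho\circ f$, multiplied by
$\prod_k(t-t_k)^{m\ell_k}$.

Let $\Aff$ be the affine space of tuples having no base point at $\infty$ and
value $\rho(z_0)$ there. The action on $\Aff$ is linear with nonzero weights;
call its fixed point $o$. A tree over $\infty$ of $p$-degree $0$ would be mapped
to $z_0$, and would be unstable. Hence $G^\circ=\mu^{-1}(\Aff)$ is the open
substack where there is no tree over $\infty$, and
$\mu\colon G^\circ\to\Aff$ is proper.

At a fixed point of $G^\circ$ the map $f$ is constant and there is one tree,
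over $0$. So the fixed locus is the space of $1$-pointed stable maps of class
$\beta$ through $z_0$, and its virtual normal bundle has Euler class
$\hbar(\hbar-\psi)$. Virtual localization \cite{GP} gives
\begin{equation}
\label{loc}
\mu_\ast[G^\circ]^{vir}=
\Bigl\langle\frac{pt}{\hbar(\hbar-\psi)}\Bigr\rangle_\beta\,[o]
\end{equation}
in the localized equivariant Chow group of $\Aff$, where $[o]\neq0$.

We now bound the dimension of $\mu(G^\circ)$. The class $\beta'$ of $f$ takes
finitely many values. Since $f$ is free or constant, the maps of class $\beta'$
with $f(\infty)=z_0$ form a family of dimension $c_1(Z)\cdot\beta'$. Free curves
move in covering families, so (\ref{eff}) gives $\kappa\cdot\beta'\geq0$, that
is, $c_1(Z)\cdot\beta'\leq p\cdot\beta'$. Besides $f$, the morphism $\mu$
remembers only the points $t_k$ with $\ell_k\geq1$ and their multiplicities.
There are at most $\ell-p\cdot\beta'$ such points. Thus
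$\dim\mu(G^\circ)\leq\ell<c_1(Z)\cdot\beta$, and the left side of (\ref{loc})
vanishes.
\end{proof}

\begin{lem}
\label{bound}
\begin{enumerate}\item[]
\item[i)] If $\phi$ is homogeneous and $\kappa\cdot\beta<-\deg\phi$, then
$i^\ast S_\beta(\phi)=0$.
\item[ii)] The sum of the terms of $I(1)$ with $\kappa\cdot\beta=0$ equals
$a\,S^X_{\tau^0}(1)$, where $a\in\Lambda$ and
$\tau^0\in A^1(X)\otimes\Lambda$. Both $a-1$ and $\tau^0$ involve only classes
with $p\cdot\beta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Denote $A^0$-components by a subscript $0$. As $X$ is not uniruled, its
invariants of nonzero degree with a point insertion vanish. The invariants of
degree zero then give
\[
I(1)_0=e^{\tau_0/\hbar}\,c(1)_0 .
\]
The $\Nov^\beta$-coefficient on the left is a multiple of
$\hbar^{\kappa\cdot\beta}$. By Lemma~\ref{point} no negative power of $\hbar$
occurs. The same is true of $c(1)_0$ and of its inverse. Hence $\tau_0=0$.

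By homogeneity $\tau_\beta\in A^{1+\kappa\cdot\beta}(X)$. So $\tau$, and with it
the operator $S^X_\tau$, involves only classes with $\kappa\cdot\beta\geq0$.
Next, $c_\beta(\phi)$ is a polynomial in $\hbar$, homogeneous of degree
$\deg\phi+\kappa\cdot\beta$. It therefore vanishes if
$\kappa\cdot\beta<-\deg\phi$, and by (\ref{qhp}) so does the
$\Nov^\beta$-coefficient of $I(\phi)$. The factors $p+m\hbar$ are invertible in
$A^\ast(X)[\hbar^{\pm1}]$, which proves i). For ii), let $a$ and $\tau^0$ be the
parts of $c(1)$ and $\tau$ with $\kappa\cdot\beta=0$.
\end{proof}

\smallskip

\noindent{\bf Differential equations.} Let $p_1=p,p_2,\ldots,p_r$ be pull-backs
of Cartier divisor classes on $M$, and let $\omega$ be an ample divisor class on
$Z$. We specialize the Novikov variables by
\begin{equation}
\label{spec}
\Nov^\beta\mapsto u^{\omega\cdot\beta}\,
q_1^{p_1\cdot\beta}\cdots q_r^{p_r\cdot\beta},
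\end{equation}
and write $q=q_1$. Since $X$ is ample on $M$, the numbers $p_j\cdot\beta$ are
bounded once $p\cdot\beta$ is fixed. So (\ref{spec}) maps $\Lambda$ to
$\KK[[q]]$, where we put
\[
\KK=\QQ((u))(q_2,\ldots,q_r),\qquad\FF=\KK(q),\qquad\EE=\KK((q)).
\]
The variable $u$ serves only to make sums over exceptional curves converge, and
is treated as a constant. Thus $\FF$ is the field of rational functions in
$q_1,\ldots,q_r$.

Let $J_X(\tau)$ be $S^X_\tau(1)$ at $\hbar=1$, specialized by (\ref{spec}). On
$A^\ast(X)\otimes\EE$ consider the operators
\[
D_j=p_j+q_j\frac{\partial}{\partial q_j}.
\]
They become the derivations $q_j\partial/\partial q_j$ when series are
multiplied by the usual prefactor $\exp(\sum_jp_j\ln q_j)$.

\begin{thm}
\label{two}
Assume (\ref{eff}). There is a mirror transformation
\[
I=a\,J_X(\tau^0),\qquad a\in1+q\KK[[q]],\quad
\tau^0\in A^1(X)\otimes q\KK[[q]],
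\]
such that the $\FF$-span and the $\EE$-span of the series
$D_1^{k_1}\cdots D_r^{k_r}I$ have the same dimension. Equivalently, the linear
differential equations over $\EE$ satisfied by $I$ are generated by those whose
coefficients are rational in $q_1,\ldots,q_r$.
\end{thm}

\begin{proof}
Take $a$ and $\tau^0$ from Lemma~\ref{bound}. Write $A=A^\ast(Z)$ and choose a
graded decomposition $A=A'\oplus A''$ with $A''=\ker i^\ast$. Put
\[
h=\dim A',\qquad W=i^\ast A\otimes\EE.
\]
It suffices to find an $\FF$-subspace $V\subset W$ which contains $I$, is stable
under the $D_j$, and satisfies $V\otimes_\FF\EE=W$.

\smallskip

{\em The Laplace transform.} For the quantum product of $Z$ we use the
specialization (\ref{spec}) with a new variable $x$ in place of $q$. Quantum
multiplication by $p$ is then an operator
$P\in\operatorname{End}(A)\otimes\KK[[x]]$. By the divisor equation,
$P|_{x=0}$ is cup product with $p$.

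For homogeneous $\phi\in A$ and $\ell\geq0$ define
\[
\sigma_\ell(\phi)=\sum_{p\cdot\beta=\ell}
\hbar^{\deg\phi+\kappa\cdot\beta}\,u^{\omega\cdot\beta}\,
q_2^{p_2\cdot\beta}\cdots q_r^{p_r\cdot\beta}\;
\bigl(i^\ast S_\beta(\phi)\bigr)\big|_{\hbar=1}.
\]
By Lemma~\ref{bound}~i) this lies in $i^\ast A\otimes\KK[[\hbar]]$. Extend
$\sigma_\ell$ to $A\otimes\KK[[x,\hbar]]$, linearly over $\KK[[\hbar]]$, by the
rule
\begin{equation}
\label{shift}
\sigma_\ell(xg)=\hbar\,\sigma_{\ell-1}(g),\qquad\sigma_{-1}=0.
\end{equation}
The $\Nov^\beta$-coefficient of $\alpha\ast\phi$ has degree
$\deg\phi+1-p\cdot\beta+\kappa\cdot\beta$. Hence (\ref{qde}) becomes
\begin{equation}
\label{qde2}
\sigma_\ell(\alpha\ast\phi)=
\hbar\,(i^\ast\alpha+\partial_\alpha)\,\sigma_\ell(\phi),
\end{equation}
where $\partial_\alpha$ multiplies the term of class $\beta$ by
$\alpha\cdot\beta$. Taking $\alpha=p$ and using (\ref{shift}), we get
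\begin{equation}
\label{qde3}
\sigma_\ell\bigl(\hbar x\,\partial_xg+Pg\bigr)=\hbar\,(p+\ell)\,\sigma_\ell(g)
\end{equation}
for all $g\in A\otimes\KK[[x,\hbar]]$. Now set
\[
\Phi(g)=\sum_{\ell\geq0}q^\ell\,(p+1)\cdots(p+\ell)\,\sigma_\ell(g).
\]
By (\ref{shift}), $\Phi(x^kg)$ is divisible by $\hbar^k$. So $\Phi$ extends to a
continuous $\FF[[\hbar]]$-linear map
\[
\Phi\colon A\otimes\FF[[x,\hbar]]\longrightarrow W[[\hbar]].
\]
By Lemma~\ref{bound}~ii) and (\ref{zero}) we have
\begin{equation}
\label{lead}
\Phi(1)\big|_{\hbar=0}=I,\qquad
\Phi(\phi)\big|_{q=0}=\hbar^{\deg\phi}\,i^\ast\phi .
\end{equation}

\smallskip

{\em Relations.} Let $B\subset A\otimes\FF[[x,\hbar]]$ consist of those $g$ for
which $g|_{x=0}$ lies in $A''\otimes\FF[[\hbar]]$. For $\phi\in A''$ we have
$p\phi=i_\ast i^\ast\phi=0$. So $Pg$ is divisible by $x$ for $g\in B$, and we
may put
\[
g^\flat=\hbar\,\partial_xg+x^{-1}Pg.
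\]
We claim that
\begin{equation}
\label{rel}
\Phi(g-q\,g^\flat)=0\qquad\text{for all }g\in B.
\end{equation}
By linearity and continuity we may assume that $g$ has coefficients in $\KK$.
Then $\sigma_0(g)=0$ by (\ref{zero}). For $\ell\geq1$, equations (\ref{shift})
and (\ref{qde3}) give $(p+\ell)\sigma_\ell(g)=\sigma_{\ell-1}(g^\flat)$. Summing
over $\ell$ yields $\Phi(g)=q\,\Phi(g^\flat)$, which is (\ref{rel}).

\smallskip

{\em The rank.} Modulo $\hbar$, the map $g\mapsto g-q\,g^\flat$ is an
$\FF[[x]]$-linear map between the free modules
$(xA'\oplus A'')\otimes\FF[[x]]$ and $(A'\oplus A'')\otimes\FF[[x]]$. Its matrix
is
\[
\begin{pmatrix}x\cdot1_{A'}&0\\0&1_{A''}\end{pmatrix}-q\,C(x),
\]
where $C(x)$ has entries in $\KK[[x]]$. The coefficient of $x^h$ in the
determinant is a polynomial in $q$ with constant term $1$. In particular it is
not zero, so the cokernel has dimension at most $h$ over $\FF$. By successive
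approximation in $\hbar$, the cokernel of $g\mapsto g-q\,g^\flat$ itself is
generated by $h$ elements over $\FF[[\hbar]]$.

Let $U\subset W((\hbar))$ be the $\FF((\hbar))$-span of the image of $\Phi$. By
(\ref{rel}) its dimension is at most $h$. On the other hand, let
$\phi_1,\ldots,\phi_h$ be a homogeneous basis of $A'$. By (\ref{lead}), the
series $\Phi(\phi_1),\ldots,\Phi(\phi_h)$ form a basis of $W((\hbar))$ over
$\EE((\hbar))$. So they are also a basis of $U$ over $\FF((\hbar))$.

\smallskip

{\em Removing $\hbar$.} Apply (\ref{qde2}) with $\alpha=p_j$ and with
$\alpha=\kappa$. Since $i^\ast\kappa=0$, we obtain
\[
\hbar D_j\Phi(\phi)=\Phi(p_j\ast\phi),\qquad
\hbar\Bigl(\hbar\frac{\partial}{\partial\hbar}-\deg\phi\Bigr)\Phi(\phi)
=\Phi(\kappa\ast\phi).
\]
The right sides lie in $U$. By the Leibniz rule, $U$ is stable under the $D_j$
and under $\hbar\,\partial/\partial\hbar$. Being finite dimensional over the
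complete field $\FF((\hbar))$, it is also $\hbar$-adically closed. If
$v=\sum_{k\geq0}\hbar^kv_k$ lies in $U$, then so does
\[
\prod_{k=1}^m\Bigl(1-\frac{\hbar}{k}\frac{\partial}{\partial\hbar}\Bigr)v
=v_0+O(\hbar^{m+1})
\]
for every $m$, and therefore $v_0\in U$. Repeating this, we see that
$V=U\cap W$ contains all the $\hbar$-coefficients of all elements of $U$.

It follows that $V$ contains $I$ and spans $W$ over $\EE$. Elements of $W$ which
are independent over $\FF$ are independent over $\FF((\hbar))$, so
$\dim_\FF V\leq h$. Hence $V\otimes_\FF\EE=W$. Finally $V$ is stable under the
$D_j$, because $U$ and $W$ are.
\end{proof}

\noindent{\em Remark~1.} If the $p_j$ restrict to a basis of $A^1(X)$, then
$\tau^0$ is a change of the coordinates $\ln q_j$, and Theorem~\ref{two}
describes the whole small quantum $\mathcal D$-module generated by $J_X$. One
obtains complex coefficients by choosing any field embedding $\QQ((u))\to\CC$.

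\section{The Calabi-Yau operator}

We first show that the hypothesis (\ref{eff}) excludes only cones. The last part
of the proof is the argument of Wahl \cite{W} on vector fields vanishing along
an ample divisor.

\begin{lem}
\label{cone}
Let $M$ be an extension of a Calabi-Yau manifold $X$ of dimension $n\geq2$. If
$H^0(Z,K_Z+X)=0$, then $M$ is a cone.
\end{lem}

\begin{proof}
By adjunction, the connecting map $H^0(X,K_X)\to H^1(Z,K_Z)$ is injective. Its
Serre dual $H^n(Z,\oh_Z)\to H^n(X,\oh_X)$ is therefore surjective. By Hodge
symmetry there is a holomorphic $n$-form $\eta$ on $Z$ which restricts to a
volume form on $X$.

The reflexive sheaf $\mathcal F=\oh_M(K_M+X)$ is trivial on $X$. Kodaira
vanishing gives $H^1(X,\oh_X(-kX))=0$ for $k\geq1$, so the maps
\[
H^1(M,\mathcal F(-(k+1)X))\to H^1(M,\mathcal F(-kX))
\]
are surjective for $k\geq1$. These groups vanish for $k\gg0$ by the lemma of
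Enriques-Severi-Zariski. Hence $H^1(M,\mathcal F(-X))=0$, and the trivialization
on $X$ lifts to a section $\Omega$ of $\mathcal F$. The divisor of $\Omega$
misses the ample divisor $X$, so it is empty.

On the smooth locus of $M$ define a vector field $\xi$ by
$\iota_\xi\Omega=\eta$. Since $\Omega$ has a simple pole along $X$, the field
$\xi$ vanishes on $X$. If $y$ is a local equation of $X$, the restriction of
$\xi(y)/y$ to $X$ does not depend on the choice of $y$, and is therefore a
constant. It is nonzero because $\eta|_X\neq0$, and we scale it to be $1$.

Regard $F_k=H^0(M,\oh_M(kX))$ as a space of rational functions. As $M$ is
normal, $\xi$ preserves $F_k$, and it acts on $F_k/F_{k-1}$ as the scalar $-k$.
Thus $F_k=R_0\oplus\cdots\oplus R_k$, where $R_j$ is the eigenspace with
eigenvalue $-j$, and $R_jR_{j'}\subset R_{j+j'}$. This says that
$\bigoplus_kF_k=R[t]$ with $R=\bigoplus_jR_j$.
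\end{proof}

Next we recall the classical invariants of a fourth order operator \cite{Wi}.
Let $\partial=d/dy$. By dividing by the leading coefficient and conjugating, any
such operator can be brought to a unique monic form without a $\partial^3$ term,
its {\em reduced form}. The coefficients of the reduced form are differential
rational expressions in the original ones. For the operators equivalent to
(\ref{qd}) the reduced form is self-adjoint:
\[
\partial^4+\partial f_2\partial+f_0.\qquad\text{We put}\qquad
\theta=f_0-\tfrac{3}{10}f_2''-\tfrac{9}{100}f_2^2 .
\]
Under a change of variable $y=y(\tilde y)$, with $\dot y=dy/d\tilde y$, the
solutions of the reduced form are multiplied by $\dot y^{-3/2}$, and
\begin{equation}
\label{transf}
\tilde f_2=f_2\,\dot y^2+5\{y,\tilde y\},\qquad
\tilde\theta=\theta\,\dot y^4 .
\end{equation}
Here $\{\ ,\ \}$ is the Schwarzian derivative. Suppose $\theta\neq0$, and set
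\[
\lambda=\frac{\theta'}{4\theta},\qquad
\Theta=f_2-5\bigl(\lambda'-\tfrac12\lambda^2\bigr).
\]
The expression $\lambda'-\frac12\lambda^2$ is the Schwarzian of
$\int\theta^{1/4}dy$. The chain rule for the Schwarzian gives
$\tilde\Theta=\Theta\,\dot y^2$. Consequently
\[
j=\frac{\Theta^2}{\theta}\qquad\text{and, if $j'\neq0$,}\qquad
j_1=\frac{\Theta}{(j')^2}
\]
are unchanged by conjugation and by change of variable. When $j$ is not
constant, they determine the reduced form in any variable: one recovers in turn
$\Theta$, $\theta$, $f_2$ and $f_0$.

\begin{proof}[Proof of Theorem~\ref{one}]
If $K$ is constant, take $w=Q$ and $f_0=f_2=0$. Otherwise write
$K=K_0+K_dQ^d+\cdots$ with $d\geq1$ and $K_d\neq0$. By the theorem of Ionel and
Parker \cite{IP} the $n_d$ are integers, so $K\in\ZZ[[Q]]$.

\smallskip

{\em The invariants of (\ref{qd}).} Use the variable $t=\ln Q$ and put
$k=K'/2K$. The reduced form of (\ref{qd}) is
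\[
K^{1/2}\partial^2K^{-1}\partial^2K^{1/2}=(\partial-k)^2(\partial+k)^2 .
\]
Up to terms at least quadratic in $k$ and its derivatives, we have $f_2=4k'$ and
$f_0=k'''$, hence $\theta=-k'''/5$. This gives
\[
f_2=O(Q),\qquad
\theta=-\frac{d^4K_d}{10K_0}Q^d+\cdots,\qquad
\Theta=\frac{5d^2}{32}+O(Q).
\]
Therefore, if $N$ is a multiple of $10\,d\,K_0K_d$,
\begin{equation}
\label{jint}
j\in\gamma\,Q^{-d}\bigl(1+Q\,\ZZ[1/N][[Q]]\bigr)
\qquad\text{for some }\gamma\in\QQ^\ast.
\end{equation}
In particular $j$ is not constant, and $j_1\in\QQ((Q))$ is defined.

\smallskip

{\em Rationality.} By Lemma~\ref{cone}, Theorem~\ref{two} applies. Take $r=1$,
so that $\KK=\QQ((u))$. Write $i^\ast p=eH$, $i^\ast\omega=bH$ and $\tau^0=gH$
with $g\in q\KK[[q]]$. The series $I,D_1I,D_1^2I,D_1^3I$ are independent over
$\EE$, as one sees at $q=0$. So $I$ satisfies a unique monic equation of order
four, and by Theorem~\ref{two} its coefficients lie in $\KK(q)$.

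By (\ref{qde}) for $X$, the components of $e^{H\ln Q}J_X$ form a basis of
solutions of (\ref{qd}). By the divisor equation, the equation for $I$ is
therefore obtained from (\ref{qd}) by the substitution
\begin{equation}
\label{subst}
Q=u^bq^e\exp g(q)
\end{equation}
and conjugation by $a$. Hence the embedding $\KK((Q))\to\KK((q))$ defined by
(\ref{subst}) sends $j$ and $j_1$ into $\KK(q)$.

Let $L=\QQ(j,j_1)\subset\QQ((Q))$. The fields $\KK$ and $\QQ((Q))$ are linearly
disjoint over $\QQ$ inside $\KK((Q))$, so $L\otimes_\QQ\KK$ embeds in $\KK(q)$.
Thus $L$ is a function field in one variable over $\QQ$, and it has genus zero
by L\"uroth's theorem. The $Q$-adic valuation is a place of $L$ with residue
field $\QQ$. Hence $L=\QQ(w_0)$ for some $w_0=Q^m+\cdots$ with $m\geq1$. Put
\[
w=w_0^{1/m}\in Q+Q^2\QQ[[Q]],
\]
and let (\ref{pf}) be the reduced form of (\ref{qd}) in the variable $\ln w$.
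Since $j,j_1\in\QQ(w)$, its coefficients lie in $\QQ(w)$. They vanish at $w=0$
by (\ref{transf}), because $t=\ln w+O(w)$. Its solutions are those of
(\ref{qd}) multiplied by
\begin{equation}
\label{hol}
I_0=\bigl((Dt)^3K/K_0\bigr)^{-1/2}=1+O(w).
\end{equation}
In particular $I_1=t\,I_0$. This proves i).

\smallskip

{\em Integrality.} By (\ref{jint}), the series $(j/\gamma)^{-1/d}$ lies in
$Q+Q^2\ZZ[1/N][[Q]]$. Since $j$ is a rational function of $w$ over $\QQ$, the
same series lies in $w+w^2\ZZ[1/N][[w]]$ after $N$ is enlarged. Such series form
a group under composition. Hence $Q\in w+w^2\ZZ[1/N][[w]]$, and (\ref{hol})
gives $I_0\in\ZZ[1/N][[w]]$. This proves iii).

\smallskip

{\em Regularity.} We have $D_Q=(Dt)^{-1}D$. So over $\ZZ[1/N][[w]]$ the operator
(\ref{pf}) factors as
\[
a_0\,D\,a_1\,D\,a_2\,D\,a_3\,D\,a_4,
\]
where the $a_k$ are units. Reduce modulo a large prime. After passing from
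rational functions to Laurent series, the differential module of (\ref{pf})
becomes a successive extension of trivial modules of rank one, so its
$p$-curvature is nilpotent. By Katz's theorem \cite[Theorem~13.0]{Ka}, a
connection on a curve over $\QQ$ with nilpotent $p$-curvature at almost all
primes has regular singularities and rational exponents. This proves ii).
\end{proof}

\noindent{\em Remark~2.} A smooth divisor with ample normal bundle in a
projective manifold $Y$ becomes ample on a birational contraction of $Y$
\cite[III.4.2]{Ha}. So Theorem~\ref{one} applies to every Calabi-Yau $3$-fold
with $b_2=1$ which is a divisor with ample normal bundle in a $4$-fold $Y$ not
birational to $X\times\PP^1$. In particular $Y$ may be the zero locus of a
section of any vector bundle on any projective manifold. Unlike in the
hyperplane principle of \cite{T}, no condition is placed on the first Chern
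class of $Y$ away from $X$. For the Pfaffian $3$-fold one takes for $Y$ a
$4$-dimensional linear section of the Pfaffian variety. By \cite{T}, the
resulting operator (\ref{pf}) is equivalent to R\o dland's.

\end{document}
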